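\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=2.4cm]{geometry}
\usepackage{algorithm,algpseudocode}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\cB}{\mathcal B}
\newcommand{\sD}{\mathsf D}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\avg}{avg}
\DeclareMathOperator{\artanh}{artanh}
\newcommand{\vocab}[1]{\textbf{#1}}

\title{Approximation algorithms for the random-field Ising model\\ on random graphs at every temperature and disorder strength}
\author{Claude}
\date{Autonomous unpublished manuscript}

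\begin{document}
\maketitle

\begin{abstract}
When external fields of both signs are allowed, approximating the ferromagnetic Ising partition function is equivalent to \#BIS. For centered random fields on a sparse Erd\H{o}s--R\'enyi graph, polynomial-time algorithms have been known at high temperature and at strong disorder, where correlations decay. We remove both restrictions. For every average degree, every temperature and every positive variance of the fields, with high probability there is a fully polynomial-time randomized approximation scheme and a polynomial-time sampler. The same holds for arbitrary fields perturbed by independent noise of bounded density. The main step is to show that the Bethe approximation of a typical instance is correct up to a polynomial factor, and remains so along a random self-reduction. The proof uses no information about the phase diagram, so it also applies at critical points and at points of phase coexistence.
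\end{abstract}

\section{Introduction}
\label{sec:intro}

The ferromagnetic Ising model shows that a phase transition need not be a computational barrier: if the external fields all have the same sign, its partition function can be approximated in polynomial time on every graph and at every temperature~\cite{JS93}. With fields of both signs the problem becomes equivalent to \#BIS, the problem of approximately counting independent sets in bipartite graphs~\cite{DGGJ04,GJ07}. Whether \#BIS has a polynomial-time approximation scheme is a central open question, and it is not clear what hard instances should look like.

Helmuth, Lee, Perkins, Ravichandran and Wu~\cite{HLPRW} proposed the random field Ising model as an average-case version of this question. They gave algorithms for bounded-degree graphs and for sparse Erd\H{o}s--R\'enyi graphs when the variance of the fields is large enough to force decay of correlations. They asked what happens for moderate and weak disorder, and whether ferromagnetism helps. These regimes contain the features that make mixed fields difficult. The system may be ordered or critical, and no symmetry of the instance determines the relative weights of its phases.

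We answer these questions for Erd\H{o}s--R\'enyi graphs: the ferromagnetic model is tractable at all temperatures and all positive disorder strengths.

\begin{definition}
Fix $\beta>0$. An \vocab{instance} is a pair $I=(G,h)$, where $G=(V,E)$ is a graph on $V=\{1,\dots,n\}$ and $h\in\R^V$. Its \vocab{Ising measure} and \vocab{partition function} are
\[
\mu_I(\sigma)=\frac{w_I(\sigma)}{Z(I)},\qquad Z(I)=\sum_{\sigma\in\{\pm1\}^V}w_I(\sigma),\qquad
w_I(\sigma)=\exp\Big(\beta\sum_{xy\in E}\sigma_x\sigma_y+\sum_{x\in V}h_x\sigma_x\Big).
\]
\end{definition}

\begin{theorem}
\label{thm:main}
Let $\Delta>0$, $\beta>0$ and $H>0$ be arbitrary. Let $G\sim\mathcal G(n,\Delta/n)$, and let the external fields be independent $\mathcal N(0,H)$ random variables. With probability $1-o(1)$ over $I=(G,h)$, there is an FPRAS for $Z(I)$ and a polynomial-time sampling scheme for $\mu_I$.
\end{theorem}

\begin{remark}
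\label{rem:general}
We prove Theorem~\ref{thm:main} for every \vocab{smoothed instance}. By this we mean that all edges and fields are independent, and that for some constants $\Delta_0,\Delta,\kappa>0$,
\begin{enumerate}
\item each pair of vertices is an edge with a probability in $[\Delta_0/n,\Delta/n]$;
\item each $h_x$ has a density bounded by $\kappa$.
\end{enumerate}
The fields need not be centered or identically distributed. For example, an adversary may choose any fields before the graph is drawn, provided that noise of a fixed small variance is then added. The first condition includes sparse stochastic block models with positive parameters.
\end{remark}

\begin{remark}
The algorithms depend only on $\beta,\Delta_0,\Delta,\kappa$. For each $\delta>0$ there is a set of instances of probability at least $1-\delta$ on which they are correct for all tolerances $\epsilon$ simultaneously, with running time $(n/\epsilon\delta)^{C}$. The exponent $C$ depends on the four parameters, and our bound on it is very large.
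\end{remark}

The algorithms are guided by the Bethe approximation. Let $S(p)=-p\log p-(1-p)\log(1-p)$. For $p,q\in[0,1]$, let $\psi(p,q)$ be the maximum of $\beta\,\E[\sigma\sigma']-\mathrm I(\sigma;\sigma')$ over pairs of $\pm1$ random variables with $\P(\sigma=1)=p$ and $\P(\sigma'=1)=q$, where $\mathrm I$ is mutual information. The \vocab{Bethe free energy} of $I$ is
\begin{equation}
\label{e:bethe}
\Phi(I)=\max_{b\in[0,1]^V}\cB_I(b),\qquad
\cB_I(b)=\sum_{xy\in E}\psi(b_x,b_y)+\sum_{x\in V}\big(S(b_x)+h_x(2b_x-1)\big).
\end{equation}
It is a lower bound on $\log Z(I)$~\cite{Ruozzi}, and it can be approximated in polynomial time~\cite{WJapprox}. The usual Bethe prediction concerns an error $o(n)$. We prove that the error is logarithmic, with an exponential tail.

\begin{theorem}
\label{thm:bethe}
There are $C,c>0$, depending only on $\beta,\Delta_0,\Delta,\kappa$, such that a smoothed instance $I$ on $n\ge2$ vertices satisfies
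\[
\P\big(\log Z(I)-\Phi(I)>r\big)\le n^Ce^{-cr}\qquad\text{for all }r\ge0.
\]
In particular, with high probability a deterministic polynomial-time algorithm approximates $Z(I)$ within a polynomial factor.
\end{theorem}

To prove this we draw a configuration from $\mu_I$ and reveal noisy observations of randomly chosen spins. Each observation adds $\pm\beta$ to one field. The partition function splits exactly over the two outcomes, whereas the Bethe approximation gains a nonnegative \emph{defect}. In expectation, the error $\log Z-\Phi$ is at most the sum of the defects. We show that, up to terms which can be absorbed, the defect of the $k$th observation is $O(1/k+1/n)$.

There are two parts to this estimate. First, after $k$ observations the average interaction between two random vertices is of order $1/k$, by exchangeability and monotonicity. Second, the defect at a vertex is bounded by such interactions, plus defects at distance about $L$ weighted by \emph{squared} correlations. The sum of the unsquared correlations at distance $L$ is essentially $O(L)$, as otherwise a few more random edges would create long-range order. Squaring gains a factor $(\tanh\beta)^L$, so the recursion for the defect contracts even at a critical point. The resulting bounds hold throughout the sequence of observations, and a random walk on the tree of outcomes turns them into the algorithms of Theorem~\ref{thm:main}.

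\subsection{Background}

On $\mathcal G(n,\Delta/n)$ with fields of both signs, polynomial-time algorithms were known when $\Delta\tanh\beta<1$~\cite{MS13} and when $H$ is large in terms of $\beta$ and $\Delta$~\cite{HLPRW}. Later work on the random field model analyzed Glauber dynamics under spatial mixing or strong disorder, on $\mathbb Z^d$~\cite{EEGP} and on bounded-degree graphs~\cite{Han}. For arbitrary instances, Liu and Yin~\cite{LY26} recently obtained running time $\exp(\widetilde O(n^{1/3}))$. There are also algorithms for \#BIS-hard problems under expansion, spectral or girth hypotheses~\cite{JKP20,Narang}, and low-temperature algorithms for homogeneous models on random regular graphs~\cite{GS26,KOT26,LiYang}. In our setting the marginals vary from vertex to vertex, and we have no explicit description of the phases. The Bethe prediction for ferromagnets in a nonnegative field on locally tree-like graphs, with error $o(n)$, is due to Dembo and Montanari~\cite{DM10}.

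Several of our tools are known. The basic properties of $\Phi$ are due to Ruozzi~\cite{Ruozzi} and to Weller and Jebara~\cite{WJapprox,WJclamp}. Reducing correlations by random observations is the idea behind pinning lemmas~\cite{Mon08,RT12} and stochastic localization~\cite{Eldan}, which was applied to the random field model in~\cite{EEGP}. The two-replica cluster representation is from~\cite{CMR98}. Krzakala, Ricci-Tersenghi and Zdeborov\'a~\cite{KRZ10} compared squared and unsquared correlations to rule out a spin-glass phase. The walk on a self-reduction tree is due to Sinclair and Jerrum~\cite{SJ89}. It was combined with variational lower bounds in~\cite{LY26}, and studied with estimates that are accurate only on average in~\cite{Rohatgi}. Our contribution is the bound on the defect and the resulting logarithmic bound on the Bethe error.

\subsection{Future Directions}

Our results do not cover arbitrary bounded-degree graphs or lattices, and they do not decide the worst-case complexity of \#BIS. The density of the fields is used at one point, in the proof of Lemma~\ref{l:defect}, and it would be interesting to allow atoms. We expect the method to extend to random regular graphs, with switchings in place of edge insertions, but we have not proved this. We also do not know how to derandomize the algorithms, or how to certify efficiently that a given instance is good.

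\subsection{Organization of the paper}

Section~\ref{sec:det} contains estimates that hold for every instance. In Section~\ref{sec:random} we apply them to smoothed instances and prove Theorem~\ref{thm:bethe}. Theorem~\ref{thm:main} is proved in Section~\ref{sec:alg}. Appendix~\ref{a:bethe} reviews the known properties of $\Phi$, and Appendix~\ref{a:alg} states the algorithms.

\subsection{Preliminaries and notation}

\paragraph{Approximate counting and sampling.}
An \vocab{FPRAS} is a randomized algorithm which, given $I$ and $\epsilon>0$, returns a number in $[e^{-\epsilon}Z(I),e^\epsilon Z(I)]$ with probability at least $3/4$. A \vocab{polynomial-time sampling scheme} returns a configuration whose law is within total variation distance $\epsilon$ of $\mu_I$. Both must run in time polynomial in $n$ and $1/\epsilon$. As the fields are real, we count arithmetic operations, comparisons and evaluations of $\exp$ and $\log$ at unit cost.

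\paragraph{Notation.}
We write $\tau=\tanh\beta$, and $\avg_z$ for the average over $z\in V$. Positive constants $C,c$ may change from line to line. They depend only on $\beta,\Delta_0,\Delta,\kappa$ and on any parameters displayed as subscripts. We assume that $n$ is large, since bounded $n$ is covered by adjusting constants.

A function on a box in $\R^d$ is \vocab{supermodular} if its increments in each coordinate are nondecreasing in the other coordinates. Maximizing over some of the coordinates preserves this property~\cite{Topkis}. By the FKG inequality, $\log Z$ is supermodular in the fields.

\section{Deterministic estimates}
\label{sec:det}

In this section $I=(G,g)$ is an arbitrary instance. Its \vocab{gap} is $\Gamma(I)=\log Z(I)-\Phi(I)$. The following facts are known; see Appendix~\ref{a:bethe}.

\begin{lemma}
\label{l:facts}
\begin{enumerate}
\item[(i)] $\max_\sigma\log w_I(\sigma)\le\Phi(I)\le\log Z(I)$. The quantity $\Phi$ is additive over components, and equals $\log Z$ on forests.
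\item[(ii)] The function $\psi$ is continuous and supermodular, $|\psi|\le\beta$, and $\psi(1,q)=-\psi(0,q)=\beta(2q-1)$.
\item[(iii)] For each $x\in V$, the function $q\mapsto\max\{\cB_I(b):b_x=q\}-S(q)$ is convex on $[0,1]$.
\item[(iv)] A number $\hat\Phi(I)\in[\Phi(I)-1,\Phi(I)]$ can be computed in time polynomial in $n$.
\end{enumerate}
\end{lemma}

Thus $0\le\Gamma\le n\log2$, and $\Phi$ is supermodular in the fields. Adding an edge, or adding $\pm\beta$ to one field, changes each of $\log Z$ and $\Phi$ by at most $\beta$.

\subsection{Probes and the defect}

A \vocab{probe} $(z,s)\in V\times\{\pm1\}$ adds $s\beta$ to the field at $z$. We denote the resulting instance by $I^{z,s}$. For a list $Y$ of vertices, $I^{Y,s}$ has a probe of sign $s$ at each entry of $Y$. Repeated vertices are allowed, and $\Phi$ and $\log Z$ are supermodular in the amounts added by separate probes. We have
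\begin{equation}
\label{e:split}
Z(I^{z,+})+Z(I^{z,-})=2\cosh\beta\cdot Z(I).
\end{equation}
The \vocab{defect} measures the failure of this identity for $e^\Phi$:
\[
a(I,z)=\log\frac{e^{\Phi(I^{z,+})}+e^{\Phi(I^{z,-})}}{2\cosh\beta\cdot e^{\Phi(I)}},\qquad \bar a(I)=\avg_z a(I,z).
\]
Define the Bethe and exact \vocab{messages}, both of which lie in $[-\beta,\beta]$, by
\[
y(I,z)=\tfrac12\big(\Phi(I^{z,+})-\Phi(I^{z,-})\big),\qquad
y^*(I,z)=\tfrac12\log\frac{Z(I^{z,+})}{Z(I^{z,-})}=\artanh\big(\tau\langle\sigma_z\rangle_I\big).
\]
Their discrepancy is $\rho(I,z)=|y(I,z)-y^*(I,z)|$. The \vocab{interaction} of $z$ with $Y$ is
\[
D(I,z,Y)=\big[y(I^{Y,+},z)-y(I^{Y,-},z)\big]+\big[y^*(I^{Y,+},z)-y^*(I^{Y,-},z)\big].
\]
Both brackets are nonnegative by supermodularity. For a single vertex $w$, a direct computation gives
\begin{equation}
\label{e:response}
\langle\sigma_z\rangle_{I^{w,+}}-\langle\sigma_z\rangle_{I^{w,-}}=\frac{2\tau\Cov_I(\sigma_z,\sigma_w)}{1-\tau^2\langle\sigma_w\rangle_I^2},
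\qquad\text{so}\qquad D(I,z,w)\ge2\tau^2\Cov_I(\sigma_z,\sigma_w).
\end{equation}

\begin{lemma}
\label{l:probe}
For every $I$ and $z$ we have $0\le a(I,z)\le1$, and the following hold.
\begin{enumerate}
\item[(a)] The function $\alpha_z(q)=\max_b\{\cB_I(b)+\psi(q,b_z)\}$ has the form
\[
\alpha_z(q)=\mathrm{const}+y(I,z)(2q-1)-d_z(q),
\]
where $d_z$ is continuous and concave, and $0\le d_z\le C_0\,a(I,z)$.
\item[(b)] Choose $s$ with probability proportional to $Z(I^{z,s})$, and let $\Gamma'=\Gamma(I^{z,s})-\Gamma(I)$. Then
\[
\E\,\Gamma'\ge c_1\rho(I,z)^2-a(I,z),\qquad |\Gamma'|\le\min\{2\beta,\,2\rho(I,z)+a(I,z)\}.
\]
\end{enumerate}
Here $C_0,c_1>0$ depend only on $\beta$.
\end{lemma}

\begin{proof}
Attach a new leaf with zero field to $z$. Lemma~\ref{l:facts}(iii), applied at this leaf, shows that $\alpha_z$ is convex. Its endpoint values are $\Phi(I^{z,\mp})$. Let $d_z$ be its chord minus $\alpha_z$.

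Optimizing the conditional law of the leaf given the spin at $z$ shows that
\[
\max_q\{S(q)+\psi(q,b_z)\}=\log(2\cosh\beta)
\]
for every $b_z$, with a maximizer satisfying $|2q-1|\le\tau$. Hence $S(q_*)+\alpha_z(q_*)=\Phi(I)+\log(2\cosh\beta)$ for some $q_*$ with $|2q_*-1|\le\tau$. The sum of $S$ and the chord is at most $\log(e^{\alpha_z(0)}+e^{\alpha_z(1)})$, so $0\le d_z(q_*)\le a(I,z)$. Concavity now gives (a). Also $a\le\log(e^\beta/\cosh\beta)\le1$.

For (b), put $\pi_s=e^{sy}/(2\cosh y)$ and $\pi^*_s=e^{sy^*}/(2\cosh y^*)$. Then $s$ has law $\pi^*$, and $\Gamma'=\log(\pi_s^*/\pi_s)-a(I,z)$. The first inequality follows from Pinsker's inequality and $|y|,|y^*|\le\beta$. The second follows because $\log\pi_s$ is $2$-Lipschitz in $y$.
\end{proof}

The next lemma gives a rough bound on the defect. Write $M(\sigma)=\tau\avg_z\sigma_z$.

\begin{lemma}
\label{l:rough}
If $\mu_I(|M-t|>\delta)\le\delta^j$ for some $t\in[-1,1]$, $\delta>0$ and integer $j\ge1$, then $\bar a(I)\le\Gamma(I)/j+3\delta$.
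\end{lemma}

\begin{proof}
Let $Y=(z_1,\dots,z_j)$ be independent uniform vertices, and fix a sign $s$. Supermodularity and $\Phi\le\log Z$ give
\[
\sum_i\big(\Phi(I^{z_i,s})-\Phi(I)\big)\le\Phi(I^{Y,s})-\Phi(I)\le\Gamma(I)+\log\frac{Z(I^{Y,s})}{Z(I)}.
\]
Exponentiate, average over $Y$ and take $j$th roots:
\[
\avg_z e^{\Phi(I^{z,s})-\Phi(I)}\le e^{\Gamma(I)/j}\cosh\beta\cdot\|1+sM\|_{L^j(\mu_I)}
\le e^{\Gamma(I)/j}\cosh\beta\cdot(1+st+3\delta).
\]
Summing over $s$ yields $\avg_ze^{a(I,z)}\le e^{\Gamma(I)/j}(1+3\delta)$. Apply Jensen's inequality.
\end{proof}

\subsection{The defect in a tree-like neighborhood}
\label{s:tree}

Fix an integer $L\ge2$ and a vertex $v$. Let $B$ be the ball of radius $L$ around $v$, and let $F$ be the set of edges that meet $B$. We call $v$ \vocab{tree-like} if $F$ contains no cycle. In this case let $X$ and $Y$ be the sets of vertices at distance $L$ and $L+1$ from $v$, and let $p(\cdot)$ denote the parent in the tree rooted at $v$. Put
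\[
I'=(G-F,g),\qquad \sD=2\sum_{z\in Y}D(I',z,Y\setminus\{z\}),\qquad
\lambda_x=C_0\sum_{z\in Y:\,p(z)=x}a(I',z)\quad(x\in X).
\]
Let $\nu$ be the Ising measure on the tree $G[B]$ with fields $g_x+\sum_{z\in Y:\,p(z)=x}y(I',z)$. For $x\in X$, let $\nu_x$ be the Ising measure obtained by deleting the leaf $x$ from this model.

\begin{lemma}
\label{l:tree}
If $v$ is tree-like, then the following hold, with $C$ independent of $L$.
\begin{enumerate}
\item[(a)] The marginal of $\mu_I$ on $B$ is within total variation distance $C\big(\sD+\sum_{z\in Y}\rho(I',z)\big)$ of $\nu$.
\item[(b)] $\bar a(I')\le\bar a(I)+2\avg_zD(I',z,Y)$.
\item[(c)] There are nonnegative functions $J_x$ of the instance, for $x\in X$, such that
\begin{equation}
\label{e:local}
a(I,v)\le\sum_{x\in X}e^{\lambda_x}J_x+e^{C|Y|}\sum_{z\ne w\in Y}a(I',z)\,a(I',w)+2\sD,
\end{equation}
and, with all other fields held fixed,
\begin{equation}
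\label{e:smooth}
\int_\R J_x\,dg_x\le C\tau^L\lambda_x\Cov_{\nu_x}(\sigma_v,\sigma_{p(x)}).
\end{equation}
\end{enumerate}
\end{lemma}

\begin{proof}
For $q\in[0,1]^Y$, let $\alpha(q)=\max_b\{\cB_{I'}(b)+\sum_{z\in Y}\psi(q_z,b_z)\}$. This is jointly supermodular in $q$ and the fields. As the vertices of $B$ are isolated in $I'$,
\begin{equation}
\label{e:glue}
\Phi(I)=\mathrm{const}+\max_{b\in[0,1]^B}\Big\{\cB_{(G[B],g)}(b)+\alpha\big((b_{p(z)})_{z\in Y}\big)\Big\}.
\end{equation}
The same formula, with the same constant and the same $\alpha$, holds for $I^{v,\pm}$ if the probe is added to $(G[B],g)$.

\emph{Separating the boundary.} Let $\alpha_z,d_z$ be as in Lemma~\ref{l:probe} for $I'$. Consider the increment of $\alpha$ when coordinate $z$ goes from $0$ to $q_z$. It lies between its value when all other coordinates are $0$ and its value when they are all $1$. These two cases add the field $-\beta$, respectively $\beta$, on $Y\setminus\{z\}$. The increment $\alpha_z(q_z)-\alpha_z(0)$ corresponds to adding the field $0$, so it lies in the same interval. The length of this interval is largest at $q_z=1$, where it is at most $2D(I',z,Y\setminus\{z\})$. Telescoping gives
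\begin{equation}
\label{e:separate}
\Big|\alpha(q)-\mathrm{const}-\sum_{z\in Y}\alpha_z(q_z)\Big|\le\sD.
\end{equation}

The same argument shows that the exact log-partition function of $I'$, with probes $(z,s_z)_{z\in Y}$, is within $\sD$ of $\mathrm{const}+\sum_zy^*(I',z)s_z$. Taking $s_z=\sigma_{p(z)}$ proves (a).

For (b), first let $z\notin B$. By \eqref{e:glue} and supermodularity, the effect of a probe $(z,s)$ on $\Phi(I)$ lies between its effects on $\Phi((I')^{Y,-})$ and $\Phi((I')^{Y,+})$. So does its effect on $\Phi(I')$. These two bounds differ by at most $2D(I',z,Y)$, and hence $|a(I,z)-a(I',z)|\le2D(I',z,Y)$. For $z\in B$ we have $a(I',z)=0$. This proves (b).

\emph{Expanding in the boundary defects.} For $x\in X$ let $d_x=\sum_{z\in Y:\,p(z)=x}d_z$. It is concave and takes values in $[0,\lambda_x]$. It is the infimum of its affine majorants $q\mapsto q\,t(1)+(1-q)t(-1)$, all of which have $t\ge0$. Let $\mathcal U_x$ be the closure of the set of corresponding functions $1-e^{-t}\colon\{\pm1\}\to[0,1]$. It contains the constant $1-e^{-\lambda_x}$. Define
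\[
Q(\nu)=\max_{u_x\in\mathcal U_x}\E_\nu\prod_{x\in X}\big(1-u_x(\sigma_x)\big),\qquad
k_x(q)=\min_{u\in\mathcal U_x}\big\{q\,u(1)+(1-q)u(-1)\big\}.
\]
Then $Q(\nu)\ge e^{-\sum_x\lambda_x}$, and $k_x$ is concave with values in $[0,\lambda_x]$.

Let $Z_\nu$ be the partition function of $\nu$. Since $\Phi=\log Z$ on trees, \eqref{e:glue} and \eqref{e:separate} show that $\Phi(I)$ is within $\sD$ of $\mathrm{const}+\log(Z_\nu Q(\nu))$. The same holds for $I^{v,s}$ and the probed measure $\nu^s$. Choose $s$ with probability proportional to $Z_{\nu^s}$, so that $\E_s\nu^s=\nu$. By \eqref{e:split},
\begin{equation}
\label{e:aQ}
a(I,v)\le2\sD+\log\frac{\E_sQ(\nu^s)}{Q(\nu)}.
\end{equation}

Write $q_x=\nu(\sigma_x=1)$. We claim that
\begin{equation}
\label{e:bonf}
1-\sum_xk_x(q_x)\le Q(\nu)\le1-\sum_xk_x(q_x)+C\sum_{x\ne x'}\lambda_x\lambda_{x'}.
\end{equation}
The lower bound follows from $\prod(1-u_x)\ge1-\sum u_x$. For the upper bound, take a maximizer $(u_x)$. Each $u_x$ has the smallest mean in $\mathcal U_x$ under $\nu$ reweighted by the other factors, so that mean is at most $\lambda_x$. Since $x$ is a leaf, reweighting by a function of the other spins changes its marginal probabilities by a factor at most $e^{4\beta}$. Thus $\E_\nu u_x\le C\lambda_x$ and $\E_\nu[u_xu_{x'}]\le C\lambda_x\lambda_{x'}$. The second Bonferroni inequality gives the claim. It holds equally for $\nu^s$.

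Set $q_x^s=\nu^s(\sigma_x=1)$ and
\[
J_x=k_x(q_x)-\E_sk_x(q_x^s)\in[0,\lambda_x].
\]
By \eqref{e:bonf}, the logarithm in \eqref{e:aQ} is at most $e^{\sum_x\lambda_x}\big(\sum_xJ_x+C\sum_{x\ne x'}\lambda_x\lambda_{x'}\big)$. To obtain \eqref{e:local}, use $\sum_x\lambda_x\le C_0|Y|$, together with $J_xe^t\le J_x+\lambda_xte^t$ for $t=\sum_{x'\ne x}\lambda_{x'}$.

\emph{Integrating over a field.} We can write $2q_x^\pm-1=\tanh(g_x+\ell^\pm)$, where
\[
\ell^\pm=\sum_{z\in Y:\,p(z)=x}y(I',z)+\artanh\big(\tau\langle\sigma_{p(x)}\rangle_{\nu_x^\pm}\big)
\]
and $\nu_x^\pm$ is $\nu_x$ probed at $v$. Neither $\ell^\pm$ nor $k_x$ depends on $g_x$. Let $\ell=\ell^+-\ell^-\in[0,2\beta]$, and let $m_x=-k_x''$, a positive measure on $(0,1)$. Then
\[
J_x\le(q_x^+-q_x^-)\,m_x\big((q_x^-,q_x^+)\big)\le C\ell\int_{(q_x^-,q_x^+)}q(1-q)\,m_x(dq).
\]
Each $q$ belongs to $(q_x^-,q_x^+)$ for an interval of values of $g_x$ of length $\ell$. Moreover,
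\[
\int\min\{q,1-q\}\,m_x(dq)=2k_x(\tfrac12)-k_x(0)-k_x(1)\le2\lambda_x.
\]
Therefore $\int J_x\,dg_x\le C\ell^2\lambda_x$. By \eqref{e:response}, $\ell\le C\Cov_{\nu_x}(\sigma_v,\sigma_{p(x)})$. This covariance is at most $\tau^{L-1}$, because on a tree the conditional mean of a spin given its parent is affine with slope in $[0,\tau]$. This proves \eqref{e:smooth}.
\end{proof}

\section{Random field Ising model on random graphs}
\label{sec:random}

Let $I_0=(G,h)$ be a smoothed instance, and draw $\sigma$ from $\mu_{I_0}$. Given $(G,h,\sigma)$, draw independent probes $(z_i,s_i)_{i\ge1}$, with $z_i$ uniform and
\[
\P(s_i=s\mid G,h,\sigma,z_i)=\frac{e^{\beta s\sigma_{z_i}}}{2\cosh\beta}.
\]
Let $I_k$ be $I_0$ with the first $k$ probes added. Given $G$, $h$ and these probes, $\sigma$ has law $\mu_{I_k}$, and the next sign is chosen as in Lemma~\ref{l:probe}(b). Put $\gamma=1-1/\cosh\beta$ and $N=\lceil\gamma^{-1}n\log n\rceil$. We prove the following strengthening of Theorem~\ref{thm:bethe}.

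\begin{proposition}
\label{p:gap}
Let $\Gamma_*=\max\{\Gamma(I_0),\dots,\Gamma(I_N),-\log\mu_{I_N}(\sigma)\}$. Then $\E e^{c\Gamma_*}\le n^C$.
\end{proposition}

We use a truncated exponential moment, so that Lemma~\ref{l:rough} applies wherever the weight is significant. For parameters $\theta,\zeta\in(0,\frac12]$, to be chosen later, define
\[
u_k(x)=\exp\big(\theta\min\{x,\,2\zeta k-x\}\big),\qquad \Psi_k(x)=1+\theta\int_0^xu_k(t)\,dt\qquad(x\ge0).
\]
We have $u_k\le\Psi_k$ and $e^{\theta\min\{x,\zeta k\}}\le\Psi_k(x)\le e^{\theta x}$. Both $\log u_k$ and $\log\Psi_k$ are $\theta$-Lipschitz in $x$. Replacing $k$ by $k+1$ increases each of them by a number in $[0,1]$. Let $U_k=u_k(\Gamma(I_k))$, and set
\begin{align*}
W_k&=\E\,\Psi_k(\Gamma(I_k)),& A_k&=\E[U_k\,\bar a(I_k)],\\
R_k&=\E[U_k\avg_z\rho(I_k,z)^2],& D_k&=\E[U_k\avg_z\avg_wD(I_k,z,w)].
\end{align*}
Note that $W_k\ge1$, $\E U_k\le W_k$, and $c\le W_{k+1}/W_k\le C$. Constants without subscripts do not depend on $\theta$ or $\zeta$.

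\subsection{Exchangeability and the average interaction}

\begin{lemma}
\label{l:inter}
For all $k\ge0$,
\[
D_k\le C\theta\,(A_k+R_k+R_{k+1})+\frac{CW_k}{\theta(k+1)}.
\]
\end{lemma}

\begin{proof}
Let $U=U_{k+1}$ and $U'=u_{k+1}(\Gamma(I_k))$, and write $\|f\|^2=\E[Uf^2]$. The weights $U$, $U'$ and $U_k$ are within constant factors of each other. By Lemma~\ref{l:probe}(b), and since $a^2\le a$,
\[
\|1-U'/U\|\le C\theta\sqrt{A_k+R_k}\le C\omega,\qquad\text{where }\ \omega^2=\frac{W_k}{k+1}+\theta^2(A_k+R_k).
\]
Take either $\xi_i=s_i-\tau\sigma_{z_i}$ for all $i$, or $\xi_i=s_i-M(\sigma)$ for all $i$. Given $(G,h,\sigma)$, these variables are independent, centered and bounded by $2$. Let $\bar\xi$ be their average over $i\le k+1$. If $f$ is a function of $(G,h,\sigma)$ and the first $k+1$ probes that is symmetric in the probes, then exchangeability gives
\begin{equation}
\label{e:exch}
\E[Uf\bar\xi]=\E[Uf\xi_{k+1}]=\E[U'f\xi_{k+1}]+O(\omega\|f\|).
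\end{equation}
For $f=\bar\xi$, the last expectation is $\E[U'\xi_{k+1}^2]/(k+1)\le C\omega^2$. Hence $\|\bar\xi\|\le C\omega$ for both choices of $\xi$.

Define $\varphi(I)=\avg_z\tanh y(I,z)$ and $\varphi^*(I)=\avg_z\tanh y^*(I,z)$. The variable $\varphi^*(I_{k+1})$ is the conditional mean of $M(\sigma)$ given $G$, $h$ and the first $k+1$ probes. Both $U$ and the average $\bar s$ of the signs are functions of these data. Therefore
\[
\|\varphi^*(I_{k+1})-M\|\le\|\bar s-M\|\le C\omega,\qquad \|\varphi(I_{k+1})-M\|\le\sqrt{R_{k+1}}+C\omega.
\]

Now use \eqref{e:exch} with $f=(\varphi+\varphi^*)(I_{k+1})-2M$ and $\xi_i=s_i-\tau\sigma_{z_i}$. The conditional variance of $s_{k+1}$ given $\sigma$ and $z_{k+1}$ is $1-\tau^2$. Averaging over this sign gives
\[
\E[U'f\xi_{k+1}]=\frac{1-\tau^2}2\,\E\Big[U'\avg_w\big((\varphi+\varphi^*)(I_k^{w,+})-(\varphi+\varphi^*)(I_k^{w,-})\big)\Big]\ge cD_k.
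\]
The inequality uses that both messages are monotone in the fields and lie in $[-\beta,\beta]$. It follows that $D_k\le C\omega(\sqrt{R_{k+1}}+\omega)\le C\theta R_{k+1}+C\omega^2/\theta$.
\end{proof}

\subsection{Edge insertion and percolation}

Given $G$, $h$ and the probe locations, the signs $s_1,\dots,s_k$ have probability $Z(I_k)/(Z(I_0)(2\cosh\beta)^k)$. Inserting one edge changes this probability, and also $U_k$, by a factor at most $e^{2\beta}$. Consequently, for every nonnegative function $f$,
\begin{equation}
\label{e:insert}
\E\Big[U_k\sum_{F\subseteq E(G)}f(G-F,F)\Big]\le\E\Big[U_k\sum_{F:\,F\cap E(G)=\emptyset}(C/n)^{|F|}f(G,F)\Big].
\end{equation}
Here $f$ may also depend on $h$ and the first $k$ probes.

We next recall the two-replica cluster representation~\cite{CMR98}. Draw $\sigma^1,\sigma^2$ independently from an Ising measure, and call $x$ \vocab{active} if $\sigma^1_x\ne\sigma^2_x$. Call a pair of vertices \vocab{eligible} if both are active and they have the same value of $\sigma^1$. Declare each eligible edge \vocab{open} with probability $1-e^{-4\beta}$, independently. Given the active set and the other spins, $\sigma^1$ on the active set is a zero-field Ising model with coupling $2\beta$. The Edwards--Sokal coupling therefore gives
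\begin{equation}
\label{e:FK}
\Cov(\sigma_x,\sigma_z)=2\,\P(x\text{ and }z\text{ are active and joined by an open path}).
\end{equation}

Fix integers $L\ge2$ and $m\ge1$. \vocab{Keep} each open edge with probability $1-1/L$, independently. Let $\chi_v$ be the minimum of $m$ and the size of the cluster of $v$ in the kept edges, with $\chi_v=0$ if $v$ is inactive. Let $\bar\chi=\avg_v\chi_v$. We apply this construction to $\mu_{I_k}$.

\begin{lemma}
\label{l:perc}
There is a constant $C_1$, independent of $L$ and $m$, such that for $n$ large in terms of $L$ and $m$,
\[
\E\big[U_k\one\{\bar\chi>C_1L\}\big]\le C_{L,m}D_k.
\]
\end{lemma}

\begin{proof}
Work under the probability measure with density $U_k/\E U_k$. Condition on $h$, the first $k$ probes, $\sigma^1$, $\sigma^2$ and the kept edges. Each remaining eligible pair is absent from $G$, is a closed edge, or is an open edge that was not kept. With the states of all other pairs fixed, the weights of the last two states relative to the first are at most $C/n$ and at least $c/(Ln)$, respectively. Indeed, inserting an edge changes $U_k$, and all weights and partition functions involved, by bounded factors. Thus the open edges that were not kept dominate independent percolation on the remaining eligible pairs, with probability $\lambda/n$, where $\lambda=c/L$.

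Choose $C_1$ so that $C_1L=8/\lambda$, and suppose $\bar\chi>C_1L$. One value of $\sigma^1$ contributes at least half of $\bar\chi$. Split the kept clusters with this value into blocks of size $m$, with at most one smaller block per cluster. The block sizes $n_i$ then satisfy $\sum_in_i^2\ge2n/\lambda$.

Explore the open cluster of one block, processing one vertex at a time. For large $n$, the processed vertex recruits each unrecruited block $i$ independently, with probability at least $0.9\lambda n_i/n$. Until $n/(4\lambda m)$ vertices have been recruited, the mean number of new vertices is at least $0.9(2-\frac14)>\frac32$. Its variance is at most $m$ times its mean. By comparison with a random walk of positive drift, the exploration reaches $n/(4\lambda m)$ vertices with probability at least $c_{L,m}$.

By \eqref{e:FK}, we obtain $\E[U_k\avg_z\avg_w\Cov_{I_k}(\sigma_z,\sigma_w)]\ge c_{L,m}\E[U_k\one\{\bar\chi>C_1L\}]$. Now apply \eqref{e:response}.
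\end{proof}

\subsection{Contraction of the defect}

Call a nonnegative sequence $(p_r)_{r\ge0}$ \vocab{rapidly decreasing} if $\sum_rp_rt^r<\infty$ for every $t>0$. Put $\vartheta_k=1/(k+1)+1/n$.

\begin{lemma}
\label{l:defect}
For every $\eta>0$ there are $\zeta\in(0,\frac12]$ and a rapidly decreasing sequence $(p_r)$, independent of $n$, $k$ and $\theta$, such that for all $k\ge0$ and $\theta\in(0,\frac12]$,
\[
A_k\le\eta R_k+\sum_{r\ge0}p_rD_{k+r}+C_{\eta,\theta}\,\vartheta_kW_k.
\]
\end{lemma}

\begin{proof}
Let $v$ be a uniform vertex. We use the notation of Section~\ref{s:tree} with $I=I_k$, and let $\mathcal T$ be the event that $v$ is tree-like. The symbol $\mathcal D$ stands for a sum $\sum_rp_rD_{k+r}$ with rapidly decreasing coefficients. These may change from line to line and may depend on $L$ and $m$, but not on $n,k,\theta,\zeta$. Write $\bar a=\bar a(I_k)$ and $\bar\rho=\avg_z\rho(I_k,z)$.

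\emph{Step 1: removing the whole neighborhood.} If $\mathcal T$ fails, then $v$ lies in a connected subgraph with at most $2L+2$ edges and equally many vertices. By \eqref{e:insert},
\begin{equation}
\label{e:cycle}
\E[U_k\one_{\mathcal T^c}]\le C_LW_k/n.
\end{equation}
Let $T$ be an unlabelled rooted tree of depth at most $L+1$, with $|T|$ edges and $r$ vertices at depth $L+1$. If $f\ge0$ is symmetric in its vertex arguments, then \eqref{e:insert} also gives
\begin{equation}
\label{e:crude}
\E\big[U_k\one\{F\cong T\}f(I',Y)\big]\le\frac{C^{|T|}}{|\Aut T|}\,\E\big[U_kf(I_k,Y_r)\big],
\end{equation}
where $Y_r$ is a list of $r$ independent uniform vertices. The sum of $t^{|T|}/|\Aut T|$ over these trees is finite for every $t>0$, since it is obtained by iterating $x\mapsto e^{tx}$ a total of $L+1$ times, starting from $1$.

Changing the signs on $Y_r$ one at a time writes $D(I_k,z,Y_r)$ as a sum of $r$ pair interactions. Each is evaluated in $I_k$ with $r-1$ further probes, at uniform locations and with prescribed signs. The actual next $r-1$ probes have these signs with conditional probability at least $c^r$, and $U_k\le C^rU_{k+r-1}$. Hence, for $r\ge1$,
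\begin{equation}
\label{e:shift}
\E[U_k\avg_zD(I_k,z,Y_r)]\le C^rD_{k+r-1}.
\end{equation}
By \eqref{e:crude} and \eqref{e:shift}, both $\E[U_k\one_{\mathcal T}\sD]$ and $\E[U_k\one_{\mathcal T}\avg_zD(I',z,Y)]$ are at most $\mathcal D$. Taking expectations in \eqref{e:local}, and using \eqref{e:cycle} and \eqref{e:crude}, gives
\begin{equation}
\label{e:step1}
A_k\le\E\Big[U_k\one_{\mathcal T}\sum_{x\in X}e^{\lambda_x}J_x\Big]+\mathcal D+C_L\E[U_k\bar a^2]+C_LW_k/n.
\end{equation}

\emph{Step 2: removing one star.} For the first term of \eqref{e:step1} we need a constant independent of $L$, so we apply \eqref{e:insert} only to the edges at $x$. After they are removed, $x$ is isolated and $v$ is still tree-like. The instance $I'$ is unchanged, and the new tree measure is $\nu_x$. To reinsert the star we choose a parent $p$ at distance $L-1$ from $v$, an isolated vertex $x$, and a set of $j\ge0$ children. This choice has weight $(C/n)^{j+1}$, and $e^{\lambda_x}\le C^j$.

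Condition on a graph in which $x$ is isolated, and on the probe locations. Then $h_x$, $\sigma_x$ and the signs of the probes at $x$ are independent of the other fields and signs. The joint density of $(h_x,\sigma_x)$ is at most $\kappa$, and given $\sigma_x$ the signs are independent of $h_x$. Thus the field $g_x$ of $I_k$ has conditional density at most $2\kappa$. The weight $U_k$ does not depend on $g_x$, because an isolated vertex contributes nothing to $\Gamma$. We may therefore integrate over $g_x$ using \eqref{e:smooth}. The sum of $\lambda_x$ over $x$ and the children, with the weights above, is at most
\[
\sum_{j\ge1}\frac{C^{j+1}}{(j-1)!}\,\bar a(I')\le C\bar a(I').
\]
It follows that
\begin{equation}
\label{e:step2}
\E\Big[U_k\one_{\mathcal T}\sum_{x\in X}e^{\lambda_x}J_x\Big]\le C\tau^L\,\E\big[U_k\one_{\mathcal T}\,\bar a(I')\,K\big],
\qquad K=\sum_{p:\,\mathrm{dist}(v,p)=L-1}\Cov_\nu(\sigma_v,\sigma_p).
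\end{equation}

\emph{Step 3: bounding the correlations.} We have $K\le|F|$. By \eqref{e:crude}, the event $|F|>m$ contributes at most $t_{L,m}A_k$ to the right side of \eqref{e:step2}, where $t_{L,m}\to0$ as $m\to\infty$ for fixed $L$.

Suppose $|F|\le m$. By \eqref{e:FK}, $\Cov_\nu(\sigma_v,\sigma_p)$ is twice the probability that the path from $v$ to $p$ is open when the replicas are drawn from $\nu$. An open path of length $L-1$ is kept with probability at least $1/e$. Lemma~\ref{l:tree}(a) therefore gives
\[
K\le2e\,\E[\chi_v\mid I_k,v]+Cm\Big(\sD+\sum_{z\in Y}\rho(I',z)\Big).
\]
Multiply by $\bar a(I')\le1$. In the first term, replace $\bar a(I')$ by $\bar a$ using Lemma~\ref{l:tree}(b) and $\chi_v\le m$, and then average over $v$. Estimate the other terms by Step 1. This gives
\[
\E\big[U_k\one_{\mathcal T}\one\{|F|\le m\}\,\bar a(I')K\big]\le2e\,\E[U_k\bar a\bar\chi]+\mathcal D+C_{L,m}\E[U_k\bar a\bar\rho].
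\]
Since $\bar a\bar\chi\le m$, Lemma~\ref{l:perc} yields $\E[U_k\bar a\bar\chi]\le C_1LA_k+C_{L,m}D_k$.

The total coefficient of $A_k$ on the right side of \eqref{e:step1} is thus $CL\tau^L+t_{L,m}$. Fix $L$, and then $m$, so that it is at most $\frac12$. We obtain
\[
\tfrac12A_k\le\mathcal D+C\,\E[U_k(\bar a\bar\rho+\bar a^2)]+CW_k/n.
\]
As $C\bar a\bar\rho\le\frac\eta4\bar\rho^2+C^2\bar a^2/\eta$, there is a constant $C_\eta'$, independent of $\theta$ and $\zeta$, with
\begin{equation}
\label{e:step3}
\tfrac12A_k\le\tfrac\eta4R_k+\mathcal D+C'_\eta\,\E[U_k\bar a^2]+CW_k/n.
\end{equation}

\emph{Step 4: absorbing the quadratic term.} Fix $\delta\in(0,\frac12)$ with $4\delta C'_\eta\le\frac14$, and put $j=\lfloor\delta^2k/(4\log(1/\delta))\rfloor$. Choose $\zeta\le\delta^2/8$ so small that $j\ge1$ and $3\zeta k\le\delta j$ for all $k\ge k_1(\delta)$. For such $k$, let $\bar s$ be the average of $s_1,\dots,s_k$. Hoeffding's inequality gives $\P(|M(\sigma)-\bar s|>\delta)\le2e^{-\delta^2k/2}$. By Markov's inequality, outside an event of probability $2e^{-\delta^2k/4}$,
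\[
\mu_{I_k}(|M-\bar s|>\delta)\le e^{-\delta^2k/4}\le\delta^j.
\]
If also $\Gamma(I_k)\le3\zeta k$, then $\bar a\le4\delta$ by Lemma~\ref{l:rough}. If $\Gamma(I_k)>3\zeta k$, then $U_k\le e^{-\theta\zeta k}$. In all cases $U_k\le e^{\theta\zeta k}$ and $\bar a\le1$. Hence
\[
\E[U_k\bar a^2]\le4\delta A_k+C_\delta e^{-\theta\zeta k}\le4\delta A_k+C_{\eta,\theta}\vartheta_kW_k.
\]
Increasing $C_\delta$ covers $k<k_1$. Substitution in \eqref{e:step3} completes the proof.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:bethe}}

\begin{proof}[Proof of Proposition~\ref{p:gap}]
We begin at time $N$. Condition on $(G,h)$, and let $P(\sigma,o)$ be the joint law of the configuration and the first $N$ probes. If $\sigma$ and $\sigma'$ differ at $d$ vertices, then
\[
\sum_o\sqrt{P(o\mid\sigma)P(o\mid\sigma')}=(1-\gamma d/n)^N\le n^{-d}.
\]
Using $\sqrt{P(o)}\le\sum_{\sigma'}\sqrt{P(\sigma',o)}$ and $2\sqrt{P(\sigma)P(\sigma')}\le P(\sigma)+P(\sigma')$, we get
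\begin{equation}
\label{e:terminal}
\E\big[\mu_{I_N}(\sigma)^{-1/2}\mid G,h\big]=\sum_{\sigma,o}\sqrt{P(\sigma,o)P(o)}\le(1+1/n)^n\le e.
\end{equation}
By Lemma~\ref{l:facts}(i), $\Gamma(I_N)\le-\log\mu_{I_N}(\sigma)$. Therefore $W_N\le e$.

We now work backwards. For $|t|\le2\beta$ and $x,x+t\ge0$,
\[
\Psi_{k+1}(x+t)-\Psi_k(x)\ge\theta u_k(x)(t-C\theta t^2).
\]
For small $\theta$, Lemma~\ref{l:probe}(b) then gives
\begin{equation}
\label{e:drift}
W_k-W_{k+1}\le\theta\big(2A_k-\tfrac12c_1R_k\big).
\end{equation}
Take $\eta=c_1/16$, and take $\zeta$ from Lemma~\ref{l:defect}. Let $k_0\ge1$, and let $(f_k)$ be any positive nondecreasing sequence with $f_N=1$. For a sequence $(X_k)$ write $[X]=\sum_{k=k_0}^{N-1}f_kX_k$.

Multiply Lemma~\ref{l:defect} by $f_k$ and sum over $k$. When $k+r\le N-2$, bound $D_{k+r}$ by Lemma~\ref{l:inter} and use that $f$ is nondecreasing. For each $r$ at most $r+1$ values of $k$ remain, and they satisfy $D_{k+r}\le CW_{k+r}\le C^{r+1}W_N$. Since $(p_r)$ is rapidly decreasing,
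\[
[A]\le\eta[R]+C\theta\big([A]+[R]\big)+C_\theta[\vartheta W]+C.
\]
Fix $\theta$ small enough that this implies $[A]\le\frac14c_1[R]+C[\vartheta W]+C$. The terms in $R$ then cancel in \eqref{e:drift}, which leaves
\begin{equation}
\label{e:sum}
\sum_{k=k_0}^{N-1}f_k(W_k-W_{k+1})\le C_2[\vartheta W]+C_2.
\end{equation}
The constant $C_2\ge1$ does not depend on $k_0$ or $f$.

Choose a constant $k_0$ with $2C_2\vartheta_k\le\frac12$ for $k\ge k_0$, and define $f$ by $f_{k-1}=(1-2C_2\vartheta_k)f_k$. Summation by parts shows that the left side of \eqref{e:sum} is at least $2C_2[\vartheta W]-W_N$. Thus $[\vartheta W]\le C$. Since $\sum_{k\le N}\vartheta_k\le C\log n$, we have $f_k\ge n^{-C}$. It follows that $W_k\le n^C$ for $k_0\le k\le N$, and hence for all $k\le N$.

It remains to remove the truncation. Let $k\le N$ and $0\le r\le n\log2$, and put $k'=\max\{k,\lfloor r/(1+4\beta)\rfloor\}\le N$. If $\Gamma(I_k)>r$, then $\Gamma(I_{k'})>r/2$. Therefore
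\[
\P(\Gamma(I_k)>r)\le W_{k'}\,e^{-\theta\min\{r/2,\,\zeta k'\}}\le n^Ce^{-cr}.
\]
For larger $r$ the probability is zero. A union bound over $k$, together with \eqref{e:terminal}, gives $\P(\Gamma_*>r)\le n^Ce^{-cr}$. Halving $c$ proves the proposition.
\end{proof}

Theorem~\ref{thm:bethe} follows from $\Gamma(I_0)\le\Gamma_*$, Markov's inequality and Lemma~\ref{l:facts}.

\section{Approximate counting and sampling}
\label{sec:alg}

We use a version of the Sinclair--Jerrum walk~\cite{SJ89} that tolerates poor estimates on a small part of the tree. Write $Z=Z(I_0)$ and $\mu=\mu_{I_0}$.

Given $z_1,\dots,z_N$, form a binary tree of depth $N+n$. A node $x$ at depth $k\le N$ specifies $s_1,\dots,s_k$, and has \vocab{mass} $Z_x=Z(I_k)/(2\cosh\beta)^k$. A node at depth $N+j$ also specifies $\sigma_1,\dots,\sigma_j$. Its mass is the total weight in $I_N$ of the configurations with these spins, divided by $(2\cosh\beta)^N$. The root has mass $Z$, and by \eqref{e:split} every internal mass is the sum of the masses of the two children. A leaf chosen in proportion to its mass has the law of $(s_1,\dots,s_N,\sigma)$ from Section~\ref{sec:random}, given $G$, $h$ and the locations.

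Each mass is an explicit factor times the partition function of an instance on the unfixed vertices. Replacing that partition function by $e^{\hat\Phi}$ gives a computable estimate $\hat Z_x\le Z_x$. At leaves we take $\hat Z_x=Z_x$. By Lemma~\ref{l:facts}(i), every node on the path to the leaf $(s,\sigma)$ satisfies
\begin{equation}
\label{e:path}
Z_x/\hat Z_x\le e^{\Gamma_*+1}.
\end{equation}
Attach a new node $o$ above the root, and give the edge above each node $x$ the conductance $\hat Z_x$. The conductance $\hat Z=e^{\hat\Phi(I_0)}$ at $o$ does not depend on the locations.

A \vocab{trial with horizon $T$} draws $z_1,\dots,z_N$ and $t\in\{1,\dots,T\}$ uniformly, and runs the random walk with these conductances for $t$ steps from $o$. It succeeds if the walk has not returned to $o$ and is at a leaf. It then outputs the configuration of that leaf. A trial takes time $T\cdot n^{O(1)}$.

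\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Proposition~\ref{p:gap}, with probability at least $1-\delta$ the instance satisfies $\E[e^{c\Gamma_*}\mid G,h]\le n^C/\delta$. Fix such an instance and let $\epsilon\in(0,\frac14)$. With $R=(n^C/\delta\epsilon)^{1/c}$ we have
\begin{equation}
\label{e:goodleaf}
\P(e^{\Gamma_*}>R\mid G,h)\le\epsilon.
\end{equation}
Let $d=N+n+1$ and $T=\lceil6d^2R/\epsilon\rceil$.

The total conductance at each level below a node $x$ is at most $Z_x$. Hence the expected time for the walk to go from $x$ to its parent is at most $2dZ_x/\hat Z_x$. Let $T_o$ be the hitting time of $o$. If a leaf $\ell$ has $e^{\Gamma_*}\le R$, then \eqref{e:path} gives $\E_\ell T_o\le2ed^2R$, so $\P_\ell(T_o>T)\le\epsilon$.

By reversibility, for every leaf $\ell$ and every $t\ge1$,
\[
\hat Z\;\P_o(\text{at }\ell\text{ at time }t\text{, without returning to }o)=Z_\ell\;\P_\ell(T_o=t).
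\]
Sum over $t\le T$ and over the leaves with configuration $\sigma$, and average over the locations. We find that a trial outputs $\sigma$ with probability
\[
\frac{Z}{T\hat Z}\,\tilde\mu(\sigma),\qquad\text{where}\quad 0\le\tilde\mu(\sigma)\le\mu(\sigma)\quad\text{and}\quad\sum_\sigma\tilde\mu(\sigma)\ge1-2\epsilon.
\]
The last inequality uses \eqref{e:goodleaf}.

Conditioned on success, the output is therefore within total variation distance $2\epsilon$ of $\mu$. The success probability $p$ satisfies $(1-2\epsilon)Z\le T\hat Zp\le Z$. Since $\hat Z\le Z$, we also have $p\ge1/(2T)$. Thus $\lceil2T\log(1/\epsilon)\rceil$ trials produce a sample with total variation error at most $3\epsilon$. By Chebyshev's inequality, $\lceil8T/\epsilon^2\rceil$ trials estimate $p$ within a factor $1\pm\epsilon$ with probability at least $3/4$, which determines $Z$ within a factor $1\pm3\epsilon$. Rescaling $\epsilon$ and taking $\delta=1/n$ proves the theorem, in the generality of Remark~\ref{rem:general}.
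\end{proof}

\begin{thebibliography}{99}

\bibitem{CMR98} L.~Chayes, J.~Machta and O.~Redner. Graphical representations for Ising systems in external fields. \emph{J. Stat. Phys.} 93, 1998.

\bibitem{DM10} A.~Dembo and A.~Montanari. Ising models on locally tree-like graphs. \emph{Ann. Appl. Probab.} 20, 2010.

\bibitem{DGGJ04} M.~Dyer, L.~A. Goldberg, C.~Greenhill and M.~Jerrum. The relative complexity of approximate counting problems. \emph{Algorithmica} 38, 2004.

\bibitem{EEGP} A.~El Alaoui, R.~Eldan, R.~Gheissari and A.~Piana. Fast relaxation of the random field Ising dynamics. arXiv:2311.06171.

\bibitem{Eldan} R.~Eldan. Thin shell implies spectral gap up to polylog via a stochastic localization scheme. \emph{Geom. Funct. Anal.} 23, 2013.

\bibitem{GS26} A.~Galanis and D.~\v{S}tefankovi\v{c}. Low-temperature sampling via equilibrium disagreements. arXiv:2611.08416.

\bibitem{GJ07} L.~A. Goldberg and M.~Jerrum. The complexity of ferromagnetic Ising with local fields. \emph{Combin. Probab. Comput.} 16, 2007.

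\bibitem{Han} Y.~Han. Glauber dynamics for random field Ising models on bounded degree graphs and MLSI. arXiv:2605.02002.

\bibitem{HLPRW} T.~Helmuth, H.~Lee, W.~Perkins, M.~Ravichandran and Q.~Wu. Approximation algorithms for the random-field Ising model. arXiv:2108.11889.

\bibitem{JKP20} M.~Jenssen, P.~Keevash and W.~Perkins. Algorithms for \#BIS-hard problems on expander graphs. \emph{SIAM J. Comput.} 49, 2020.

\bibitem{JS93} M.~Jerrum and A.~Sinclair. Polynomial-time approximation algorithms for the Ising model. \emph{SIAM J. Comput.} 22, 1993.

\bibitem{KOT26} N.~Kocurek, S.~Oveis Gharan and D.~Tjowasi. Sampling from the hardcore model on random regular bipartite graphs above the uniqueness threshold. arXiv:2604.21847.

\bibitem{KRZ10} F.~Krzakala, F.~Ricci-Tersenghi and L.~Zdeborov\'a. Elusive spin-glass phase in the random field Ising model. \emph{Phys. Rev. Lett.} 104, 2010.

\bibitem{LiYang} Z.~Li and K.~Yang. An FPRAS for antiferromagnetic Ising models on random regular bipartite graphs. arXiv:2608.18612.

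\bibitem{LY26} J.~Liu and Y.~Yin. Approximating \#BIS in $\exp(\widetilde O(n^{1/3}))$ time. arXiv:2611.06657.

\bibitem{Mon08} A.~Montanari. Estimating random variables from random sparse observations. \emph{Eur. Trans. Telecommun.} 19, 2008.

\bibitem{MS13} E.~Mossel and A.~Sly. Exact thresholds for Ising--Gibbs samplers on general graphs. \emph{Ann. Probab.} 41, 2013.

\bibitem{Narang} I.~Narang. The C-3PO framework: algorithms for \#BIS-hard problems on graphs with low threshold rank or high girth. arXiv:2610.42011.

\bibitem{RT12} P.~Raghavendra and N.~Tan. Approximating CSPs with global cardinality constraints using SDP hierarchies. \emph{SODA}, 2012.

\bibitem{Rohatgi} D.~Rohatgi et al. Taming imperfect process verifiers: a sampling perspective on backtracking. Preprint, 2025.

\bibitem{Ruozzi} N.~Ruozzi. The Bethe partition function of log-supermodular graphical models. \emph{NIPS}, 2012.

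\bibitem{SF06} D.~Schlesinger and B.~Flach. Transforming an arbitrary minsum problem into a binary one. Technical report, TU Dresden, 2006.

\bibitem{SJ89} A.~Sinclair and M.~Jerrum. Approximate counting, uniform generation and rapidly mixing Markov chains. \emph{Inform. and Comput.} 82, 1989.

\bibitem{Topkis} D.~M. Topkis. Minimizing a submodular function on a lattice. \emph{Oper. Res.} 26, 1978.

\bibitem{WJapprox} A.~Weller and T.~Jebara. Approximating the Bethe partition function. \emph{UAI}, 2014.

\bibitem{WJclamp} A.~Weller and T.~Jebara. Clamping variables and approximate inference. \emph{NIPS}, 2014.

\end{thebibliography}

\appendix

\section{The Bethe free energy}
\label{a:bethe}

In Lemma~\ref{l:facts}, the inequality $\Phi\le\log Z$ is due to Ruozzi~\cite{Ruozzi}, part (iii) is from~\cite{WJclamp}, and part (iv) is from~\cite{WJapprox}. We include short proofs in our notation.

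\paragraph{Part (ii).}
Continuity, the bound $|\psi|\le\beta$ and the endpoint values follow from the definition. The function $-\psi(p,q)-S(p)-S(q)$ is the Legendre transform of the log-partition function of one edge. Its Hessian is therefore the inverse covariance matrix of the two indicators in an edge model with marginals $p,q$. Let $r\in(0,1)$ be their correlation coefficient. In the direction $(\xi\sqrt{p(1-p)},\,\xi'\sqrt{q(1-q)})$, the second derivative of $\psi$ is
\begin{equation}
\label{e:hess}
\frac{2r\xi\xi'-r^2(\xi^2+\xi'^2)}{1-r^2}.
\end{equation}
The mixed term is positive, so $\psi$ is supermodular. Comparison with the endpoint values shows that $\psi$ is $2\beta$-Lipschitz in each variable.

\paragraph{Part (iii).}
We may assume that $G$ is connected. Fix $q\in(0,1)$ and a maximizer $b$ with $b_x=q$. It lies in the open cube, since $S$ has infinite slope at the endpoints. Let $r_e$ be the correlation coefficient of edge $e$ at $b$. Let $\xi_z$ be the maximum of $\prod r_e$ over paths from $x$ to $z$, so that $\xi_x=1$.

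Take the second derivative of $\cB_I(b)-S(b_x)$ in the direction $(\xi_z\sqrt{b_z(1-b_z)})_z$. Every edge $e=zw$ satisfies $r_e\xi_z\le\xi_w$ and $r_e\xi_w\le\xi_z$, so its term \eqref{e:hess} is nonnegative. The maximizing paths can be chosen to form a spanning tree. In this tree the edge above $z\ne x$ contributes exactly $\xi_z^2$, which cancels the term $-\xi_z^2$ from $S(b_z)$. Thus, at every interior point, the continuous function in (iii) is touched from below by a smooth function with nonnegative second derivative there. This implies convexity.

\paragraph{Part (i).}
Taking $b\in\{0,1\}^V$ gives the lower bound, and additivity is clear. On a forest, the largest entropy of a law with given edge marginals is the sum of the vertex entropies minus the edge mutual informations. The Gibbs variational principle then gives $\Phi=\log Z$. In general, bounding the convex function in (iii) by its chord shows that $e^{\Phi}$ is at most the sum of its two values with $b_x$ fixed to $0$ and $1$. Induction on $n$ gives $\Phi\le\log Z$, as in~\cite{WJclamp}.

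\paragraph{Part (iv).}
Round each coordinate of a maximizer to a multiple of $1/K$, in the direction of its field. The field terms do not decrease, and the other terms change by at most $4\beta|E|/K+nS(1/K)$. This is at most $1$ for some $K$ polynomial in $n$. On the grid, $\cB_I$ is a sum of unary terms and supermodular pair terms on a product of chains. Such a function can be maximized by one minimum-cut computation of polynomial size~\cite{SF06}.

\section{Algorithms}
\label{a:alg}

Both algorithms use the tree and estimates of Section~\ref{sec:alg}. The tree is never built: an estimate $\hat Z_x$ is computed only when the walk is next to the corresponding edge. The constants $C,c$ are those of Proposition~\ref{p:gap}.

\begin{algorithm}[h!]
\caption{One trial}
\label{alg:trial}
\begin{algorithmic}[1]
\Require Instance $(G,h)$, inverse temperature $\beta$, horizon $T$.
\State Draw $z_1,\dots,z_N\in V$ and $t\in\{1,\dots,T\}$ independently and uniformly. Set $x=o$.
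\For{$i=1\to t$}
\State Compute the conductances at $x$ using Lemma~\ref{l:facts}(iv).
\State Move $x$ to a neighbor chosen in proportion to conductance.
\State If $x=o$, \Return failure.
\EndFor
\State \Return the configuration of $x$ if $x$ is a leaf, and failure otherwise.
\end{algorithmic}
\end{algorithm}

\begin{algorithm}[h!]
\caption{Approximate sampling and counting, with error $3\epsilon$}
\begin{algorithmic}[1]
\Require Instance $(G,h)$, inverse temperature $\beta$, tolerance $\epsilon\in(0,\frac14)$, failure probability $\delta$.
\State Set $R=(n^C/\delta\epsilon)^{1/c}$ and $T=\lceil6(N+n+1)^2R/\epsilon\rceil$.
\State Run Algorithm~\ref{alg:trial} independently $\lceil8T/\epsilon^2\rceil$ times, and let $\hat p$ be the fraction of successes.
\State \emph{Sampling:} \Return the output of the first successful trial, or the all-plus configuration if there is none.
\State \emph{Counting:} \Return $T\,e^{\hat\Phi(G,h)}\,\hat p$.
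\end{algorithmic}
\end{algorithm}

\end{document}
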